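\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\huaS}{\mathfrak{S}}
\newcommand{\huaM}{\mathfrak{M}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
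\newcommand{\TT}{\mathcal{T}}
\newcommand{\Lh}{\widehat{\Lambda}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Acris}{A_{\mathrm{cris}}}
\newcommand{\Bcris}{B_{\mathrm{cris}}^{+}}
\newcommand{\BdR}{B_{\mathrm{dR}}^{+}}
\newcommand{\An}{\mathbb{A}_n}
\newcommand{\Bn}{\mathbb{B}_n}
\newcommand{\Tst}{T_{\mathrm{st}}}
\newcommand{\Vst}{V_{\mathrm{st}}}
\newcommand{\bolde}{\boldsymbol{e}}
\newcommand{\boldd}{\boldsymbol{d}}

\title[Strongly divisible lattices of finite rank]{Galois lattices and strongly divisible lattices\\ of finite rank over $W(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field with perfect residue field $k$ and ramification index $e$, and let $r\geq 1$. We construct a ring $\Lambda$, free of rank $O(er\log(2er))$ over $W(k)$, such that strongly divisible $\Lambda$-lattices of weight $r$ are anti-equivalent to Galois stable $\Zp$-lattices in semi-stable representations with Hodge-Tate weights in $\{0,\ldots,r\}$. There is no restriction on $p$, $e$ or $r$, and no unipotency condition. We also show that the order of magnitude of the rank cannot be improved in general.
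\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a complete discretely valued field $K$ of characteristic $0$ with perfect residue field $k$ of characteristic $p$. Write $W=W(k)$, $K_0=W[1/p]$, $e=[K:K_0]$, and let $G_K$ be the absolute Galois group. A semi-stable representation of $G_K$ is described by a finite dimensional object, its filtered $(\varphi,N)$-module $D$ (\cite{CF00}). For $e=1$ and crystalline representations of small weight, Fontaine and Laffaille \cite{FL82} describe the $G_K$-stable lattices in equally finite terms, by strongly divisible $W$-lattices in $D$. To allow ramification and monodromy, Breuil replaced $W$ by a divided power ring $S$ of infinite rank, and conjectured in \cite{Bre02} that strongly divisible $S$-lattices of weight $r$ classify $G_K$-stable lattices with Hodge-Tate weights in $\{0,\ldots,r\}$ in two cases: when $r<p-1$, and when $r=p-1$ and the objects are unipotent. The first case is a theorem of Liu \cite{Liu08}. The second is the main theorem of Gao \cite{Gao13}, which is our starting point. With $S$ as coefficient ring one cannot go further, since for $r\geq p-1$ different Galois lattices can have the same $S$-lattice (see Proposition \ref{example}).

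Classifications in all weights are known. They use $(\varphi,\hat G)$-modules (\cite{Liu10}), Breuil-Kisin $G_K$-modules (\cite{Gao23}), or prismatic $F$-crystals (\cite{BS23}, \cite{DL21}). For crystalline representations of weight at most $p$, Pham and Yin \cite{PY26} recently gave one by Kisin modules with a connection. The coefficient rings in all these theories have infinite rank over $W$. In this paper we remove the restrictions on the weight and on unipotency, and at the same time return to modules of \emph{finite rank over $W$}.

Let $\pi$ be a uniformizer of $K$, $E=E(u)$ its minimal polynomial over $K_0$, and $\huaS=W[\![u]\!]$, with $\varphi(u)=u^p$ and $\varphi=\sigma$ the Frobenius on $W$. Given integers $n\geq r\geq 1$, put
\[
R=\huaS/E^n,\qquad b=e(n+r),\qquad m=\min\{j\geq 1:\ p^j\geq (j+1)b\}.
\]
Let $\Lambda$ be the ring of those $(a_0,\ldots,a_{m-1};c)\in R^m\times W$ for which some $s\in\huaS$ satisfies
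\[
a_0=s \text{ in } R,\qquad a_j\equiv\varphi^j(s) \bmod u^{(j+1)b}R\quad(0<j<m),\qquad c=s(0).
\]
Its Frobenius sends this element to $(a_1,\ldots,a_{m-1},\sigma^m(c);\sigma(c))$. It is free over $W$ of rank $enm+1$, which is $(1+o(1))\,en\log_p(er)$ when $n\leq 3r$, $p$ is fixed and $er\to\infty$. A \emph{strongly divisible $\Lambda$-lattice} is a free $\Lambda$-lattice $L\subset\Lambda\otimes_W D$ such that $\varphi(\Fil^rL)$ generates $\varphi(E)^rL$, and which satisfies an explicit finite integrality condition on the monodromy (Definitions \ref{defquasi} and \ref{defsd}).

\begin{introthm}[Theorem \ref{mainthm}]\label{A}
Let $p$, $K$ and $r\geq1$ be arbitrary, and let $n=\lfloor pr/(p-1)\rfloor+1$. The category of strongly divisible $\Lambda$-lattices of weight $r$ is anti-equivalent to the category of all $G_K$-stable $\Zp$-lattices in semi-stable representations with Hodge-Tate weights in $\{0,\ldots,r\}$. A filtered $(\varphi,N)$-module with these weights is weakly admissible if and only if it has a strongly divisible $\Lambda$-lattice.
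\end{introthm}

For $r\leq p-1$ the monodromy condition just says that $E(u)N$ preserves $R\otimes_\Lambda L$ (Proposition \ref{firstorder}). So in the weight treated by \cite{Gao13} the definition has the same shape as Breuil's, and unipotency is no longer needed. The main step towards Theorem \ref{A} concerns Kisin modules alone.

\begin{introthm}[Theorem \ref{equiv}]\label{B}
For every $n\geq r$, the category of free Kisin modules of height $\leq r$ is equivalent to the category $\Mod^\varphi_\Lambda$ of filtered $\varphi$-modules over $\Lambda$.
\end{introthm}

For $n=r=1$ this describes $p$-divisible groups over $\mathcal O_K$ by modules of finite rank over $W$ for every $e$. Fontaine's Honda systems \cite{Fon77} do so for $e<p-1$.

It is natural to ask whether a smaller ring would do, and in particular whether the logarithm is an artifact. It is not.

\begin{introthm}[Theorem \ref{lower}]\label{C}
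Suppose that $e>1$ and that all prime factors of $e$ exceed $p$. Let $\Lambda'$ be a finite flat $W$-algebra with a Frobenius lift and a surjection onto $\huaS/E^r$, on whose kernel $\varphi$ is divisible by $\varphi(E)^r$. Then $\Lambda'$ has rank greater than $er\log_p(er/2)$.
\end{introthm}

The divisibility hypothesis says only that the trivial lattice is strongly divisible. For such $e$, the rank in Theorem \ref{B} with $n=r$ is therefore asymptotically optimal, and the rank in Theorem \ref{A} is asymptotically optimal up to the factor $n/r\leq 3$. We do not know whether this last factor can be removed.

The idea behind $\Lambda$ is to record a Kisin module only through its jets at the points $\pi,\pi^p,\pi^{p^2},\ldots$. These points approach $0$ exponentially fast in valuation, whereas the denominators created by the divided Frobenius grow linearly. After $m$ steps they can therefore be replaced by $0$. Several tools are borrowed. The coordinates $a_j$ are ghost components, as in Zink's theory of displays \cite{Zin01}. The successive approximation in Theorem \ref{equiv} follows \cite[Lemma 2.2.2]{CL09} and \cite[Theorem 2.4.2]{Gao13}. The monodromy condition is a truncated form of the prismatic descent datum of \cite{DL21}, written with elements that appear in \cite[\S3.4]{AKN24}. We establish it without prismatic theory, by Liu's method (\cite{Liu10}) of using Fontaine's ideals $I^{[l]}$. A different kind of finiteness, the computation of a given lattice at finite precision, is the subject of \cite{CLu13}.

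Section 1 states the results we quote. Section 2 constructs $\Lambda$ and proves Theorem \ref{B}. Section 3 introduces strongly divisible $\Lambda$-lattices and states the main theorem, which is proved in Section 4. Section 5 contains the optimality statements.

\medskip
\noindent\textbf{Notations.}
The integers $n\geq r\geq1$, $b$, $m$ and the ring $R$ are as above throughout. Note that $p^j\geq(j+1)b$ for all $j\geq m$. Bases are written as rows $\bolde=(e_1,\ldots,e_d)$ and coordinates as columns. We put $\gamma_i(y)=y^i/i!$, and normalize the valuation $v$ by $v(p)=1$. We fix a compatible system $\underline\pi$ of $p$-power roots of $\pi$, and $G_\infty\subset G_K$ is its stabilizer.

\section{Review of $p$-adic Hodge theory}

\subsection{Period rings}
Let $C$ be the completion of $\overline K$, $\Ainf=W(\mathcal O_C^\flat)$, and $\theta:\Ainf\to\mathcal O_C$ the usual map. Let $S$ be the $p$-adically completed divided power envelope of $W[u]$ along $(E)$, and $S_{K_0}=S[1/p]$. Then $S_{K_0}/\Fil^iS_{K_0}=K_0[u]/E^i$, and $\varphi^j(E)/p\in S^\times$ for $j\geq1$. We embed $\huaS\subset\Ainf$ and $S\subset\Acris$ by $u\mapsto[\underline\pi]$, so that $E$ generates $\ker\theta$.

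Let $\varepsilon$ be a compatible system of primitive $p$-power roots of unity, $\mu=[\varepsilon]-1$ and $t=\log[\varepsilon]$. One has $\mu/E\in\Ainf$ and $\theta(\mu/E)\neq0$, and $\gamma_i(t)\to0$ in $\Acris$. Define $c:G_K\to\Zp$ by $g[\underline\pi]=[\varepsilon]^{c(g)}[\underline\pi]$. This map is surjective, since the polynomials $X^{p^j}-\pi$ are irreducible.

\begin{prop}[{\cite[Proposition 5.1.3]{Fon94}}]\label{fontaine}
If $y\in\Ainf$ and $\varphi^j(y)\in\Fil^l\BdR$ for all $j\geq0$, then $y\in\mu^l\Ainf$.
\end{prop}

\subsection{Kisin lattices}
All filtered $(\varphi,N)$-modules $D$ will satisfy $\Fil^0D_K=D_K$ and $\Fil^{r+1}D_K=0$. By \cite{CF00}, the contravariant functor $\Vst$ is an anti-equivalence from the weakly admissible ones to semi-stable representations with Hodge-Tate weights in $\{0,\ldots,r\}$.

Following \cite{Bre97}, put $\D=S\otimes_WD$, with the diagonal Frobenius and $N=-u\frac{d}{du}\otimes1+1\otimes N$. With $f_\pi:\D\to D_K$ the evaluation at $\pi$, put
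\[
\Fil^r\D=\{y\in\D:\ f_\pi(N^iy)\in\Fil^{r-i}D_K\text{ for }0\leq i<r\}.
\]
The map $(f_\pi N^i)_{i<r}:\D/\Fil^rS\cdot\D\to D_K^r$ is triangular for the $E$-adic filtration and bijective. Hence, with $d=\dim D$,
\begin{equation}\label{colength}
\dim_{K_0}\D/\Fil^r\D=e\,(rd-t_H(D)).
\end{equation}

A \emph{Kisin module} is a finite free $\huaS$-module $\huaM$ with a semi-linear $\varphi$ whose linearization has cokernel killed by $E^r$.

\begin{defn}\label{defkisin}
A \emph{Kisin lattice} in $\D$ is the $\huaS$-span $M$ of an $S_{K_0}$-basis $\bolde$ of $\D$ for which there are $A,B\in\Mat_d(\huaS)$ with
\[
AB=E^r,\qquad \varphi(\bolde)=\bolde\,\varphi(B),\qquad \Fil^r\D=\{\bolde y:\ By\in(\Fil^rS_{K_0})^d\}.
\]
Thus $M=\huaS\otimes_{\varphi,\huaS}\huaM$, where $\huaM$ is the Kisin module with matrix $B$.
\end{defn}

\begin{thm}[Breuil, Kisin, Liu]\label{known}
Let $D$ be weakly admissible. Then $V=\Vst(D)$ is functorially identified with a space of $S$-linear, $\varphi$-equivariant maps $\D\to\Bcris$, and the following hold.
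\begin{enumerate}
\item For $g\in G_K$, $h\in V$ and $y\in\D$, one has $g(h(y))=\sum_{i\geq0}\gamma_i(-c(g)t)\,(gh)(N^iy)$.
\item There is a Kisin lattice $M^0\subset\D$ such that
\[
M\longmapsto T(M):=\{h\in V:\ h(M)\subset\Ainf\}
\]
is a bijection from the Kisin lattices with $M[1/p]=M^0[1/p]$ to the $G_\infty$-stable lattices of $V$.
\item Let $f:D\to D'$ be a morphism of weakly admissible modules, and let $M$, $M'$ be as in (2). Then $f(M)\subset M'$ if and only if $f^*T(M')\subset T(M)$.
\item For $M$ as in (2) and bases $(h_i)$ of $T(M)$ and $(e_j)$ of $M$, the matrix $\Omega=(h_i(e_j))$ has nonzero determinant, and $\mu^r\Omega^{-1}\in\Mat_d(\Ainf)$.
\end{enumerate}
\end{thm}

For the identification and (1), see \cite{Bre97} and \cite[\S5.2]{Liu07}. Composition with $\varphi$ identifies Kisin's $T_{\huaS}(\huaM)$ with $T(M)$. So (2) and (3) are \cite[2.1.5, 2.1.12, 2.1.15]{Kis06}, combined with the comparison with $\D$ in \cite[\S3.2]{Liu08} and \cite[Theorem 5.4.2]{Liu07}. Part (4) is \cite[Theorem 3.2.2]{Liu07}. See also the summary in \cite[\S3]{Liu10}.

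\section{$\huaS$-modules, $\Lambda$-modules and $\Lh$-modules}

\subsection{The rings}
We compare $\huaS$ and $\Lambda$ by embedding both in a third ring $\Lh$. The elements $u$ and $\varphi^j(E)$, $j\geq1$, do not vanish at $\pi$, so they are units of $R[1/p]$.

\begin{lemma}\label{estimate}
We have $u^b\in p^{r+1}R$, and $u^b\in p\,\varphi^j(E)^rR$ for all $j\geq1$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak m=(p,E)$ of $\huaS$ contains $u^e$. The element $(\varphi^j(E)-E^{p^j})/p$ of $\huaS$ has unit constant term, so also $\mathfrak m=(\varphi^j(E),E)$. Let $g$ be $p^{r+1}$ or $p\,\varphi^j(E)^r$. Then $\mathfrak m^{r+1}=(g)+E\mathfrak m^r$. By induction $\mathfrak m^{r+l}\subset(g)+E^l\mathfrak m^r$ for all $l\geq1$. Take $l=n$.
\end{proof}

Let $\Pi=\prod_{j\geq0}R[1/p]$, with the shift $\varphi(a)_j=a_{j+1}$. Define ring homomorphisms $w,\iota:S_{K_0}\to\Pi$ by
\[
w(s)_j=\varphi^j(s),\qquad
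\iota(s)_j=\begin{cases}\varphi^j(s)&j<m,\\ \sigma^j(s(0))&j\geq m.\end{cases}
\]
They agree on $K_0$ and make $\Pi$ a $K_0$-algebra. Only $w$ commutes with $\varphi$. It is injective: an element of its kernel converges on the closed disc $|u|\leq|\pi|$ and has a zero of valuation $p^j/e$ for every $j$. We identify $\huaS$ with $w(\huaS)$.

Consider the ideal
\[
J=0\times\prod_{j\geq1}u^{(j+1)b}R
\]
of $\prod_jR$. Write $J=J_{<m}\oplus J_{\geq m}$ according to the support of a sequence, and put
\[
\Lh=\huaS+J,\qquad \Lambda=\iota(\huaS)+J_{<m}.
\]
This $\Lambda$ is the ring of the introduction. For $\RR\in\{\huaS,\Lambda,\Lh\}$ let $\Fil^r\RR=\{a\in\RR: a_0\in E^rR\}$. In each case $\RR/\Fil^r\RR=\huaS/E^r$.

\begin{lemma}\label{rings}
\begin{enumerate}
\item $\Lh=\Lambda\oplus J_{\geq m}$ and $\Lambda=\Lh\cap\Lambda[1/p]$. The ring $\Lambda[1/p]$ consists of all $a\in\Pi$ such that, for some $c\in K_0$, $a_j=\sigma^j(c)$ for all $j\geq m$. In particular $\Lambda$ is free of rank $enm+1$ over $W$.
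\item The three rings are $p$-adically complete, and local with residue field $k$. Both $\huaS$ and $\Lambda$ are $p$-adically closed in $\Lh$.
\item $\varphi(J)\subset p\,\varphi(E)^r\Lh$.
\item The three rings are stable under $\varphi$, which lifts the Frobenius modulo $p$.
\item The ideal of $\RR$ generated by $\varphi(\Fil^r\RR)$ is generated by $\varphi(E)^r$ for $\RR=\huaS$, by $\varphi(\iota(E))^r$ for $\RR=\Lambda$, and by either element for $\RR=\Lh$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $s\in\huaS$ we have $w(s)-\iota(s)\in J_{\geq m}$, because $p^j\geq(j+1)b$ for $j\geq m$. So $\Lh=\Lambda+J_{\geq m}$. The description of $\Lambda[1/p]$ holds because $u$ is a unit of $R[1/p]$ and $\huaS[1/p]\to R[1/p]\times K_0$ is onto. The components of an element of $J$ tend to $0$, so $J_{\geq m}\cap\Lambda[1/p]=0$. The rest follows.

(2) Completeness, and closedness of $\Lambda$, follow from (1). The sets $1+J$ and $1+J_{<m}$ are groups, and $\Lh/J$ and $\Lambda/J_{<m}$ are nonzero quotients of $\huaS$. So the rings are local with residue field $k$. The ideals $\{s\in\huaS:\varphi^j(s)\in(p^i,E^n)\text{ for }j\leq i\}$ decrease to $0$ as $i$ grows. By Chevalley's lemma, each power of $(p,u)$ contains one of them. Hence a sequence in $\huaS$ which converges $p$-adically in $\Lh$ converges $(p,u)$-adically in $\huaS$. The two limits have the same components, so $\huaS$ is closed.

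(3) Let $y\in J$ and $z=\varphi(y)/(p\,\varphi(E)^r)\in\Pi$. By Lemma \ref{estimate}, $z_j\in u^{(j+1)b}R$ for all $j\geq0$. Choose $s\in u^b\huaS$ lifting $z_0$. Since $p^j\geq j+1$, we have $z-w(s)\in J$.

(4) For $\Lh$ this follows from (3) and $J^2\subset pJ$. For $\Lambda$, intersect with the $\varphi$-stable ring $\Lambda[1/p]$.

(5) We have $\Fil^r\huaS=E^r\huaS$ and $\Fil^r\Lh=E^r\huaS+J$, so $\varphi(E)^r$ is a generator in these two cases. Since $\iota(E)^r-E^r\in J$, part (3) gives $\varphi(\iota(E))^r\in\varphi(E)^r(1+p\Lh)$. Finally $\varphi(\iota(E))$ is a unit of $\Lambda[1/p]$, so the case of $\Lambda$ follows from (1).
\end{proof}

\subsection{Filtered $\varphi$-modules}
Let $(\RR,\kappa)$ be one of $(\huaS,w)$, $(\Lambda,\iota)$, $(\Lh,w)$, $(\Lh,\iota)$, and put $\dd=\varphi(\kappa(E))^r$. This is a unit of $\Pi$, and the ideal $\dd\RR$ does not depend on $\kappa$.

\begin{defn}
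An object of $\Mod^\varphi_\RR$ is a finite free $\RR$-module $M$ with a submodule $\Fil^rM$ and a semi-linear map $\varphi:M\to M$, such that
\begin{enumerate}
\item $\Fil^rM\supset\Fil^r\RR\cdot M$, and $M/\Fil^rM$ is $p$-torsion free;
\item $\varphi(\Fil^rM)$ generates $\dd M$.
\end{enumerate}
Morphisms are linear maps respecting $\Fil^r$ and $\varphi$.
\end{defn}

\begin{lemma}\label{matrices}
Let $M$ be free with basis $\bolde$, and let $\Fil^rM$ satisfy (1). There are $A,B\in\Mat_d(\kappa(\huaS))$ with $AB=BA=\kappa(E)^r$ and
\[
\Fil^rM=\{\bolde y:\ By\in(\Fil^r\RR)^d\}.
\]
A semi-linear map $\varphi$ satisfies (2) if and only if $\varphi(\bolde)=\bolde\,U\varphi(B)$ with $U\in\GL_d(\RR)$.
\end{lemma}

\begin{proof}
The kernel of the surjection $\huaS^d\to M/\Fil^rM$ contains $E^r\huaS^d$, and it is free by the Auslander-Buchsbaum formula. Write it as $A\huaS^d$ and put $B=E^rA^{-1}$. The kernel is then $\{y:By\in E^r\huaS^d\}$. Applying $\kappa$ gives the first claim, as $\RR/\Fil^r\RR=\huaS/E^r$.

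Suppose that $\varphi(\bolde)=\bolde U\varphi(B)$ with $U\in\Mat_d(\RR)$. Then $\varphi(\bolde y)=\bolde U\varphi(By)$ and $\varphi(\bolde A)=\dd\,\bolde U$. By Lemma \ref{rings}(5), $\varphi(\Fil^rM)$ generates $\dd\,\bolde U\RR^d$. So (2) holds exactly when $U$ is invertible. Conversely, if $\varphi(\bolde)=\bolde\Phi$ satisfies (2), then $\Phi\varphi(A)=\dd U$ for some $U\in\Mat_d(\RR)$, and multiplying by $\varphi(B)$ gives $\Phi=U\varphi(B)$.
\end{proof}

The category $\Mod^\varphi_\huaS$ is the usual filtered form of the category of Kisin modules (cf.\ \cite[Remark 3.2]{CaL19}). A Kisin module $\huaM$ corresponds to $M=\huaS\otimes_{\varphi,\huaS}\huaM$ with $\Fil^rM=(1\otimes\varphi)^{-1}(E^r\huaM)$, and is recovered as $(\Fil^rM,E^r\dd^{-1}\varphi)$. Over $\huaS$ we may always take $U=1$, by replacing $(\bolde,B)$ with $(\bolde U,BU)$.

\subsection{Equivalence between $\huaS$-modules and $\Lambda$-modules}
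Let $\RR$ be $\huaS$ or $\Lambda$, and $M\in\Mod^\varphi_\RR$. Put $\widehat M=\Lh\otimes_\RR M$, and let $\Fil^r\widehat M$ be the kernel of $\widehat M\to(\huaS/E^r)\otimes_\RR M\to M/\Fil^rM$. This is the object of $\Mod^\varphi_{\Lh}$ given by the same matrices $A,B,U$.

\begin{thm}\label{equiv}
The functors $\Mod^\varphi_\huaS\to\Mod^\varphi_{\Lh}\leftarrow\Mod^\varphi_\Lambda$ are equivalences.
\end{thm}

\begin{proof}
Let $(\RR,\kappa)$ be $(\huaS,w)$ or $(\Lambda,\iota)$. By Lemma \ref{rings}, $\RR$ is closed in $\Lh$ and
\[
\Lh=\RR+J,\qquad J\subset\Fil^r\Lh,\qquad \dd^{-1}\varphi(J)\subset p\Lh .
\]

\textbf{Part 1: full faithfulness.} Let $M,M'\in\Mod^\varphi_\RR$ have matrices $A,B,U$ and $A',B',U'$, and let $H$ be the matrix of a morphism $\widehat M\to\widehat M'$. Then $B'HA$ has entries in $\Fil^r\Lh$, and $HU\varphi(B)=U'\varphi(B'H)$. Multiplying by $\varphi(A)$, we get
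\[
H=U'\,\dd^{-1}\varphi(B'HA)\,U^{-1}.
\]
Suppose that $H=H_0+p^iH_1$ with $H_0$ over $\RR$ and $H_1$ over $J$. This is possible for $i=0$. Then $B'H_0A$ has entries in $\Fil^r\RR$, so the formula shows that $H$ has entries in $\RR+p^{i+1}\Lh=\RR+p^{i+1}J$. By induction and closedness, $H$ has entries in $\RR$. It then defines a morphism $M\to M'$. Faithfulness is clear.

\textbf{Part 2: essential surjectivity.} Take an object of $\Mod^\varphi_{\Lh}$ with a basis $\bolde$. Lemma \ref{matrices} for $(\Lh,\kappa)$ gives $A,B$ over $\RR$ and $U\in\GL_d(\Lh)$. Suppose that
\[
U=\Gamma_iU_i,\qquad U_i\in\GL_d(\RR),\quad \Gamma_i\in1+p^i\Mat_d(J).
\]
Again this is possible for $i=0$. Replace $\bolde$ by $\bolde\Gamma_i$. Since $J\subset\Fil^r\Lh$, we can keep $A$ and $B$. The matrix of $\varphi$ becomes $U_i\varphi(B\Gamma_i)$, so $U$ becomes
\[
\dd^{-1}U_i\varphi(B\Gamma_iA)=U_i\bigl(1+\dd^{-1}\varphi(B(\Gamma_i-1)A)\bigr)\in U_i+p^{i+1}\Mat_d(\Lh).
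\]
This can be written as $\Gamma_{i+1}U_{i+1}$ with $U_{i+1}\in U_i+p^{i+1}\Mat_d(\RR)$ and $\Gamma_{i+1}\in1+p^{i+1}\Mat_d(J)$. The bases $\bolde\Gamma_0\Gamma_1\cdots\Gamma_i$ converge $p$-adically to a basis for which $U=\lim U_i\in\GL_d(\RR)$. Its $\RR$-span is the required object.
\end{proof}

\begin{corollary}
For $n=r=1$ and any $p$ and $K$, the category of $p$-divisible groups over $\mathcal O_K$ is equivalent to $\Mod^\varphi_\Lambda$, where $\Lambda\subset\mathcal O_K^m\times W$.
\end{corollary}

\begin{proof}
It is equivalent to the category of Kisin modules of height $\leq1$, by \cite{Kis06} for $p>2$ and by \cite{Kim12}, \cite{Lau14} or \cite{Liu13} for $p=2$.
\end{proof}

\section{Strongly divisible lattices}

\subsection{Quasi-strongly divisible lattices}
Let $D$ be a filtered $(\varphi,N)$-module, not assumed weakly admissible. Put $D_R=R\otimes_WD=\D/\Fil^nS\cdot\D$, and let $\Fil^rD_R$ be the image of $\Fil^r\D$. Give $\Pi\otimes_{K_0}D$ the diagonal Frobenius, and write $y\mapsto y_0$ for its projection to $D_R$. It contains $D_\Lambda=\Lambda\otimes_WD$. We also write $w$ and $\iota$ for the induced maps $\D\to\Pi\otimes_{K_0}D$ and $\D\to D_\Lambda$.

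\begin{defn}\label{defquasi}
A \emph{quasi-strongly divisible $\Lambda$-lattice} of weight $r$ is a finite free $\Lambda$-submodule $L\subset D_\Lambda$ such that $L[1/p]=D_\Lambda$ and $\varphi(\Fil^rL)$ generates $\dd L$, where $\Fil^rL=\{y\in L:y_0\in\Fil^rD_R\}$. We write $L_0$ for its image in $D_R$, a free $R$-lattice.
\end{defn}

Since $\iota(E)^rL\subset\Fil^rL$, such an $L$ is $\varphi$-stable. So it is an object of $\Mod^\varphi_\Lambda$. Note that $D=\varphi^m(L[1/p])$, because $\varphi^m(\Lambda[1/p])=K_0$.

Part (1) of the next lemma is standard (\cite[\S6.2]{Bre97}). We recall its proof because part (2) needs the estimate.

\begin{lemma}\label{section}
Let $A,B\in\Mat_d(\huaS)$ satisfy $AB=E^r$, and put $\Phi=\varphi(B)$, $\Phi_0=\Phi(0)$.
\begin{enumerate}
\item There is a unique $Y\in\Mat_d(K_0[\![u]\!])$ with $Y(0)=1$ and $\Phi\varphi(Y)=Y\Phi_0$. It lies in $\GL_d(S_{K_0})$ and converges on the open unit disc.
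\item $w(Y)=\Gamma\,\iota(Y)$ with $\Gamma\in1+\Mat_d(J_{\geq m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniqueness holds because $\varphi$ raises the $u$-adic order of an element of $uK_0[\![u]\!]$. A solution is
\[
Y=1+\sum_{i\geq0}\Phi\,\varphi(\Phi)\cdots\varphi^{i-1}(\Phi)\cdot\varphi^i(\Phi-\Phi_0)\cdot\sigma^i(\Phi_0)^{-1}\cdots\Phi_0^{-1}.
\]
As $p^r\Phi_0^{-1}$ is integral, the $i$-th term lies in $u^{p^{i+1}}p^{-r(i+1)}\Mat_d(\huaS)$. This gives convergence on the disc and in $S_{K_0}$. Since $\det B$ is a unit times a power of $E$, the element $\det\Phi/\det\Phi_0$ is a unit of $S$ with constant term $1$. Hence so is $\det Y=\prod_i\varphi^i(\det\Phi/\det\Phi_0)$.

For (2), take $\Gamma_j=1$ for $j<m$ and $\Gamma_j=\varphi^j(Y)$ for $j\geq m$. If $j\geq m$, then $p^{i+j+1}\geq(i+j+2)b$. So $\varphi^j$ of the $i$-th term has entries in $u^{(i+j+2)b}p^{-r(i+1)}R$, which lies in $u^{(j+1)b}R$ by Lemma \ref{estimate}.
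\end{proof}

\begin{prop}\label{bijection}
The map $M\mapsto L(M):=\Lambda\cdot\iota(M)$ is a bijection from the Kisin lattices in $\D$ to the quasi-strongly divisible lattices in $D_\Lambda$, and $L(M)_0=M/E^nM$. A morphism $f:D\to D'$ satisfies $f(M)\subset M'$ if and only if $f(L(M))\subset L(M')$.
\end{prop}

\begin{proof}
Let $M$ be a Kisin lattice, with $\bolde,A,B$ as in Definition \ref{defkisin}. Let $\boldd$ be the basis of $D$ obtained from $\bolde$ by setting $u=0$. By uniqueness in Lemma \ref{section}, $\boldd=\bolde Y$. Hence
\[
\iota(\bolde)=\boldd\,\iota(Y)^{-1}=\boldd\,w(Y)^{-1}\Gamma=w(\bolde)\Gamma .
\]
So $\iota(\bolde)$ is a basis of $\widehat M=\Lh\cdot w(M)$ over $\Lh$, as well as a basis of $D_\Lambda$ over $\Lambda[1/p]$. By Lemma \ref{rings}(1), $L=L(M)$ satisfies
\begin{equation}\label{intersection}
\widehat M=\Lh\cdot L,\qquad L=\widehat M\cap D_\Lambda .
\end{equation}
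Apply Lemma \ref{matrices} to $\widehat M$, with the basis $\iota(\bolde)$ and $\kappa=\iota$. The resulting $U\in\GL_d(\Lh)$ has entries in $\Lambda[1/p]$, because $D_\Lambda$ is $\varphi$-stable. So $U\in\GL_d(\Lambda)$, and $L$ is quasi-strongly divisible. The formula for $L_0$ is clear.

Obviously $f(M)\subset M'$ implies $f(L(M))\subset L(M')$. Conversely, the second inclusion gives $f(\widehat M)\subset\widehat M'$ by \eqref{intersection}. Then $f(M)\subset M'$ by Theorem \ref{equiv} and the injectivity of $w$. Taking $f$ to be the identity shows that our map is injective.

Now let $L$ be quasi-strongly divisible. By Theorem \ref{equiv}, $\Lh\cdot L=\widehat M$ for some $M\in\Mod^\varphi_\huaS$. Choose a basis $\bolde$ of $M$ with $U=1$, let $Y$ be as in Lemma \ref{section}, and put $\boldd=\bolde\,w(Y)$. By part (2) of that lemma, $\boldd$ is a basis of $\Lh[1/p]\otimes_{K_0}D$. It satisfies $\varphi(\boldd)=\boldd\Phi_0$. We claim that it is a basis of $D$.

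For $a\in\Lh[1/p]$ there is a unique $c\in K_0$ with $a_j-\sigma^j(c)\to0$, and $a\mapsto c$ is a $\varphi$-equivariant $K_0$-algebra map. It sends $\boldd$ to a basis $\boldd'$ of $D$ with $\varphi(\boldd')=\boldd'\Phi_0$. Write $\boldd=\boldd'Z$. Lemmas \ref{rings}(1) and \ref{estimate} give a constant $\ell$ such that $Z_j-1\in p^{(r+1)j-\ell}\Mat_d(R)$ for all $j\geq m$. The relation $\Phi_0\varphi(Z)=Z\Phi_0$ reads
\[
Z_j-1=\sigma^j(\Phi_0)\,(Z_{j+1}-1)\,\sigma^j(\Phi_0)^{-1}\qquad(j\geq0).
\]
Applying it $i$ times, with $i$ large, shows that $Z_j-1$ is divisible by $p^{(r+1)(j+i)-\ell-ri}$. Hence $Z=1$, which proves the claim.

Identify $S_{K_0}\otimes_\huaS M$ with $\D$ by $\bolde Y\mapsto\boldd$. This commutes with $\varphi$, and its composite with $w$ is the given inclusion $M\subset\Lh\cdot L$. Projecting to $D_R$ shows that the filtrations agree. So $M$ is a Kisin lattice, and $L(M)=\widehat M\cap D_\Lambda=L$.
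\end{proof}

\begin{prop}\label{wa}
If $D_\Lambda$ contains a quasi-strongly divisible lattice, then $D$ is weakly admissible.
\end{prop}

\begin{proof}
The argument is a variant of one direction of \cite[Theorem 1.3.8]{Kis06}. By Proposition \ref{bijection} there is a Kisin lattice, with data $\bolde,A,B$. By \eqref{colength}, $\ord_E\det A=rd-t_H(D)$. Hence $t_N(D)=v(\det B(0))=\ord_E\det B=t_H(D)$.

Let $D'\subset D$ be a nonzero subobject, $s=\dim D'$ and $h=t_H(D')$. A basis of $D'$ has the form $\bolde Y'$, where $Y'$ is a $d\times s$ matrix of analytic functions on the open unit disc. If $F$ is the matrix of $\varphi$ on $D'$, then $\varphi(BY')=Y'F$. So the nonzero vector $z=\wedge^s(BY')$ satisfies
\[
\det(F)\,z=(\wedge^sB)\,\varphi(z).
\]
Apply \eqref{colength} to $D'$. It gives an $s\times s$ matrix $Q$ over the $E$-adic completion of $K_0[u]$ with $\ord_E\det Q=rs-h$ and $BY'Q\equiv0\bmod E^r$. Thus $E^h$ divides $z$. By the displayed equation, $\varphi^j(E)^h$ divides $z$ for every $j$. So $z=\lambda^hz'$ with $z'$ analytic and $\lambda=\prod_{j\geq0}\varphi^j(E/E(0))$, and
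\[
\det(F)\,(E/E(0))^h\,z'=(\wedge^sB)\,\varphi(z').
\]
For the Gauss norm of radius $\rho\in(|\pi|,1)$ this gives $|\det F|\,\rho^{eh}|p|^{-h}|z'|_\rho\leq|z'|_{\rho^p}\leq|z'|_\rho$. Letting $\rho\to1$, we obtain $t_N(D')\geq h$.
\end{proof}

\subsection{Monodromy}
Let $x$ be a new variable, and put
\[
\qq=(E,x-1),\qquad \QQ=K_0[u,x]/\qq^n .
\]
This is a local $R$-algebra, finite dimensional over $K_0$. The monodromy is encoded by its truncated Taylor series
\[
\TT:D_R\longrightarrow\QQ\otimes_{K_0}D,\qquad s(u)\otimes y\longmapsto s(ux)\exp(-\log(x)N)\,y .
\]
In terms of the operator $N$ on $\D$, we have $\TT=\sum_{i<n}\gamma_i(-\log x)N^i$.

We need an integral structure on $\QQ$. Let $\mathcal A=K_0[u,x][1/\varphi^j(E):j\geq1]$, with $\varphi(x)=x^p$. This ring is contained in $S_{K_0}[x]$ and maps to $\QQ$, and $\varphi$ sends $\mathcal A[1/E]$ into $\mathcal A$. Put
\[
z_0=\frac{x-1}{E},\qquad z_{j+1}=\frac{\varphi(z_j)-z_j^p}{p},\qquad f_j=E^{p^j}z_j .
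\]
Then $f_0=x-1$ and $pf_{j+1}=E^{p^{j+1}}\varphi(z_j)-f_j^p$, where $\varphi(z_j)\in(x-1)\mathcal A$. By induction $f_j\in\mathcal A$, and
\[
f_j\equiv\pm(x-1)^{p^j}/p^{(p^j-1)/(p-1)}\bmod\qq^{p^j+1}.
\]
For $l=\sum l_jp^j$ written in base $p$, the element $f^{[l]}=\prod_jf_j^{l_j}$ therefore satisfies
\begin{equation}\label{leading}
f^{[l]}\equiv(\text{unit of }\Zp)\cdot\gamma_l(x-1)\bmod\qq^{l+1}.
\end{equation}
Let $\PP\subset\QQ$ be the $R$-subalgebra generated by the $f_j$. They are nilpotent in $\QQ$ and vanish for $p^j\geq n$, so $\PP$ is finite over $W$.

\begin{defn}\label{defsd}
A quasi-strongly divisible $\Lambda$-lattice $L$ is \emph{strongly divisible} if $\TT(L_0)\subset\PP\cdot L_0$. A morphism $(D,L)\to(D',L')$ is a morphism of filtered $(\varphi,N)$-modules which carries $L$ into $L'$.
\end{defn}

Since $ux\in\PP$, the condition says that the matrix of $\TT$ in one basis of $L_0$ has entries in $\PP$. If $r\leq p-1$, then $\lfloor pr/(p-1)\rfloor+1\leq p+1$, and the condition takes a familiar form.

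\begin{prop}\label{firstorder}
If $n\leq p+1$, a quasi-strongly divisible lattice $L$ is strongly divisible if and only if $E(u)N(L_0)\subset L_0$.
\end{prop}

\begin{proof}
In $\QQ$ we have $f_1=-(x-1)^p/p$ and $f_j=0$ for $j\geq2$. So $\PP=\bigoplus_{l<n}(\huaS/E^{n-l})\gamma_l(x-1)$. Also
\[
\TT=\sum_{l<n}\gamma_l(x-1)\,(-N)(-N-1)\cdots(-N-l+1).
\]
The term $l=1$ is integral exactly when $N:D_R\to D_R/E^{n-1}$ sends $L_0$ into $L_0/E^{n-1}$, that is, when $EN(L_0)\subset L_0$. In that case $N$ sends $L_0/E^i$ into $L_0/E^{i-1}$ for all $1\leq i\leq n$, so all the terms are integral.
\end{proof}

Put $\An=\Ainf/E^n$ and $\Bn=\An[1/p]=\BdR/\Fil^n$. If $L$ is quasi-strongly divisible, then $D$ is weakly admissible, and each $h\in\Vst(D)$ induces an $R$-linear map $h_n:D_R\to\Bn$. Define
\[
\Tst(L)=\{h\in\Vst(D):\ h_n(L_0)\subset\An\}.
\]

\begin{thm}[Main Theorem]\label{mainthm}
Let $p$ be any prime, $r\geq1$ and $n>pr/(p-1)$.
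\begin{enumerate}
\item $D$ is weakly admissible if and only if $D_\Lambda$ contains a strongly divisible lattice.
\item The functor $\Tst$ is an anti-equivalence from the category of strongly divisible $\Lambda$-lattices of weight $r$ to the category of $G_K$-stable $\Zp$-lattices in semi-stable representations of $G_K$ with Hodge-Tate weights in $\{0,\ldots,r\}$.
\end{enumerate}
\end{thm}

\section{Proof of the main theorem}

In this section $n>pr/(p-1)$, the module $D$ is weakly admissible, and $V=\Vst(D)$.

\subsection{Full faithfulness of $\Tst$}

\begin{prop}\label{quasi}
The map $L\mapsto\Tst(L)$ is a bijection from the quasi-strongly divisible lattices in $D_\Lambda$ to the $G_\infty$-stable lattices in $V$, and $\Tst(L(M))=T(M)$. A morphism $f:D\to D'$ satisfies $f(L)\subset L'$ if and only if $f^*\Tst(L')\subset\Tst(L)$.
\end{prop}

\begin{proof}
Any two lattices in $D_\Lambda$ are commensurable. Applying Proposition \ref{bijection} to multiplication by a power of $p$, we see that any two Kisin lattices in $\D$ are commensurable. So Theorem \ref{known} applies to all of them, and it only remains to prove $\Tst(L(M))=T(M)$.

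Clearly $T(M)\subset\Tst(L(M))$. If the inclusion is strict, there is $h\in T(M)\setminus pT(M)$ with $h/p\in\Tst(L(M))$. The row $y=h(\bolde)$ then has a nonzero reduction $\bar y$ over $\mathcal O_C^\flat$, which is divisible by $E^n$. Let $\nu\geq n$ be the least valuation of an entry of $\bar y$, normalized so that $E$ has valuation $1$. From $\varphi(y)=y\varphi(B)$ we get $\varphi(y)\varphi(A)=\varphi(E)^ry$. Hence $p\nu\leq pr+\nu$, which contradicts $n>pr/(p-1)$.
\end{proof}

\subsection{Stability of monodromy and essential surjectivity of $\Tst$}
For a function $F$ on $\Zp$, put $\Delta^lF=\sum_{a=0}^l(-1)^{l-a}\binom laF(a)$. We work with these differences rather than with powers of a chosen element of $G_K$, so $p=2$ needs no separate treatment.

\begin{lemma}\label{differences}
Let $F(a)=\sum_{i\geq0}s_i\gamma_i(at)$, where $(s_i)$ is a bounded sequence in $\Bcris$. If $F$ takes values in $\Ainf$, then $\Delta^lF\in\mu^l\Ainf$ for all $l$.
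\end{lemma}

\begin{proof}
The operator $\Delta^l$ kills $a^i$ for $i<l$. So $\Delta^lF=\sum_{i\geq l}s_i'\gamma_i(t)$ with $(s'_i)$ bounded. Since $\varphi(t)=pt$, all Frobenius iterates of this element lie in $\Fil^l\BdR$. Apply Proposition \ref{fontaine}.
\end{proof}

For $P\in\QQ$ and $a\in\Zp$, let $P(a)\in\Bn$ be the value of $P$ at $u=[\underline\pi]$, $x=[\varepsilon]^a$.

\begin{lemma}\label{order}
If $P\in\PP$, then $P(a)\in\An$ for all $a\in\Zp$. Moreover
\[
\PP=\{P\in\QQ:\ \Delta^lP\in\mu^l\An\text{ for all }l\geq0\}.
\]
\end{lemma}

\begin{proof}
The same substitution defines a $\varphi$-equivariant map from $\mathcal A[1/E]$ to the fraction field of $\Ainf$. It sends $z_0$ into $\Ainf$. As $\varphi$ lifts the Frobenius of $\Ainf/p$, it sends every $z_j$ into $\Ainf$. So any $F\in W[u,f_0,f_1,\ldots]$ takes values in $\Ainf$. Since $F\in S_{K_0}[x]$ and $[\varepsilon]^a=\exp(at)$, Lemma \ref{differences} applies to $F$. This proves the first assertion and the inclusion $\subset$.

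Conversely, let $P\neq0$ belong to the right hand side, and let $i<n$ be maximal with $P\in\qq^i$. Write
\[
P\equiv\sum_{j\leq l}c_jE^{i-j}\gamma_j(x-1)\bmod\qq^{i+1},\qquad c_j\in K,\quad c_l\neq0,\quad l\leq i.
\]
Put $\omega=\mu/E$, which is a unit of $\Bn$. Since $[\varepsilon]^a-1\equiv a\omega E\bmod E^2$, we have
\[
\Delta^lP\equiv c_l\,\omega^lE^i\bmod E^{i+1}\Bn .
\]
By hypothesis $\omega^{-l}\Delta^lP$ lies in $\An$, hence in $\An\cap E^i\Bn=E^i\An$. So $c_l\in\mathcal O_C\cap K=\mathcal O_K$. By \eqref{leading}, subtracting a suitable element of $R\,E^{i-l}f^{[l]}\subset\PP$ from $P$ lowers $l$ or raises $i$. The difference still belongs to the right hand side. After finitely many steps we reach $0$, so $P\in\PP$.
\end{proof}

\begin{prop}\label{stability}
A quasi-strongly divisible lattice $L$ is strongly divisible if and only if $\Tst(L)$ is $G_K$-stable.
\end{prop}

\begin{proof}
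Write $L=L(M)$, let $\bolde$ be a basis of $M$, and define $N_i\in\Mat_d(S_{K_0})$ by $N^i(\bolde)=\bolde N_i$. The nilpotent operator $N$ of $D$ preserves some $W$-lattice $D^\circ$, so $N$ preserves $S\otimes_WD^\circ$, and the $N_i$ are bounded. Put $X(a)=\sum_i\gamma_i(-at)N_i$. By Theorem \ref{known}(1),
\begin{equation}\label{action}
g(h(\bolde))=(gh)(\bolde)\,X(c(g))\qquad(g\in G_K,\ h\in V).
\end{equation}
Let $P\in\Mat_d(\QQ)$ be the matrix of $\TT$ in the basis $\bolde$ of $L_0$. Then $P(a)$ is the image of $X(a)$ over $\Bn$.

Suppose that $P\in\Mat_d(\PP)$. The entries of $P-1$ lie in the nilpotent ideal $(x-1)\QQ$, so $P\in\GL_d(\PP)$. By Lemma \ref{order}, $P(a)\in\GL_d(\An)$ for all $a$. If $h\in\Tst(L)$, then \eqref{action} shows that $(gh)_n(\bolde)$ has entries in $\An$. So $\Tst(L)$ is stable.

Suppose conversely that $\Tst(L)=T(M)$ is stable. We first argue as in \cite[\S3.2]{Liu10}. With $\Omega$ as in Theorem \ref{known}(4), formula \eqref{action} gives $g(\Omega)=\rho_g\,\Omega\,X(c(g))$ with $\rho_g\in\GL_d(\Zp)$. So $\mu^rX(c(g))$ has entries in $\Ainf\cap\mu^r\Bcris$, which equals $\mu^r\Ainf$ by Proposition \ref{fontaine}. Since $c$ is surjective, $X(a)\in\Mat_d(\Ainf)$ for all $a\in\Zp$. By Lemma \ref{differences}, $\Delta^lX\in\mu^l\Mat_d(\Ainf)$ for all $l$. By Lemma \ref{order}, $P\in\Mat_d(\PP)$.
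\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Propositions \ref{quasi} and \ref{stability}, for weakly admissible $D$ the strongly divisible lattices in $D_\Lambda$ correspond bijectively to the $G_K$-stable lattices in $\Vst(D)$. Stable lattices exist because $G_K$ is compact. Together with Proposition \ref{wa}, this proves (1), and shows that the functor in (2) is well defined. Since $\Vst$ is an anti-equivalence, the same bijection gives essential surjectivity, and the last assertion of Proposition \ref{quasi} gives full faithfulness.
\end{proof}

\section{Optimality}

\subsection{The order of the jets}
The next example shows why $S$ has to be replaced when $r\geq p-1$. It also shows that the bound $n>pr/(p-1)$ in Theorem \ref{mainthm} is sharp whenever $p-1$ divides $r$.

\begin{prop}\label{example}
Suppose $s=\lfloor r/(p-1)\rfloor\geq1$. For every $K$, the representation $\Qp\oplus\Qp((p-1)s)$ has two distinct $G_K$-stable lattices whose Kisin lattices span the same $S$-module and have the same image in $\D/\Fil^{ps}S\cdot\D$.
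\end{prop}

\begin{proof}
Put $c_0=E(0)/p$, $\eta=(E/c_0)^{(p-1)s}$ and $y=(u^e/c_0)^s$. The split lattice has the Kisin module $\huaM=\langle v_0,v_1\rangle$ with $\varphi(v_0)=v_0$ and $\varphi(v_1)=\eta v_1$. Since $\varphi(y)\equiv y^p\equiv\eta y\bmod p$, the module $\huaM'=\langle v_0,v_1+p^{-1}yv_0\rangle$ is also a Kisin module, and $\huaM'\neq\huaM$. It lies between $p\huaM''$ and $\huaM''=\langle p^{-1}v_0,v_1\rangle$. The lattice attached to $\huaM''$ is $G_K$-stable, with trivial action modulo $p$. So the lattice attached to $\huaM'$ is $G_K$-stable too. Finally $\varphi(y)/p$ is a unit times $u^{eps}/p$, which lies in $S$ and has image in $\huaS/E^{ps}$.
\end{proof}

\subsection{The rank of the coefficient ring}

\begin{thm}\label{lower}
Suppose that $e>1$ and that every prime factor of $e$ exceeds $p$. Let $\Lambda'$ be a $W$-algebra, finite free over $W$, with a $\sigma$-semi-linear ring endomorphism $\varphi$ lifting the Frobenius of $\Lambda'/p$. Let $q:\Lambda'\to\huaS/E^r$ be a $W$-algebra map and $\tilde u\in\Lambda'$ an element such that
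\[
q(\tilde u)=u,\qquad\varphi(\ker q)\subset\varphi(E(\tilde u))^r\Lambda'.
\]
Then $\operatorname{rank}_W\Lambda'>er\log_p(er/2)$.
\end{thm}

\begin{proof}
Put $q_j=q\circ\varphi^j$, and call $j\geq0$ \emph{small} if $p^j\leq e\max(1,r-1)$. There are more than $\log_p(er/2)$ small indices. We show that for small $j$ the maps $q_j:\Lambda'[1/p]\to K_0[u]/E^r$ are onto and belong to distinct maximal ideals. The Chinese remainder theorem then gives the bound.

\textbf{Part 1: recursions.} Let $\theta_j(a)\in\mathcal O_K$ be the value of $q_j(a)$ at $\pi$. If $r\geq2$, let $\partial_j(a)\in\mathcal O_K$ be its derivative at $\pi$. Since $\varphi(a)\in a^p+p\Lambda'$, induction on $j$ gives
\[
\theta_j(E(\tilde u))\in p\mathcal O_K,\qquad \partial_j(\Lambda')\subset p^j\mathcal O_K .
\]
As $\Lambda'=W[\tilde u]+\ker q$, we can write $\varphi(\tilde u)=F(\tilde u)+p\epsilon$ with $F\in u^p+pW[u]$ and $\epsilon\in\ker q$. By hypothesis $\varphi(\epsilon)=\varphi(E(\tilde u))^r\eta$ for some $\eta$. So $q_0(\epsilon)=0$, and $q_j(\epsilon)=q_j(E(\tilde u))^rq_{j-1}(\eta)$ for $j\geq1$. Hence $\theta_j(\epsilon)\in p^r\mathcal O_K$ and $\partial_j(\epsilon)\in p^{r+j-1}\mathcal O_K$.

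Put $y_j=\theta_j(\tilde u)$ and $d_j=p^{-j}\partial_j(\tilde u)$, and let $F_j$ be $F$ with $\sigma^j$ applied to its coefficients. Then $y_0=\pi$, $d_0=1$, and
\begin{equation}\label{recursion}
y_{j+1}\equiv F_j(y_j)\bmod p^{r+1},\qquad d_{j+1}\equiv p^{-1}F_j'(y_j)\,d_j\bmod p^{r-1}.
\end{equation}

\textbf{Part 2: valuations.} We claim that for small $j$ one can write $y_j=a_j+\varpi_j$ with $a_j\in W$, in such a way that $\nu_j=v(\varpi_j)$ satisfies
\[
0<\nu_0<\cdots<\nu_j\leq p^j/e,\qquad\gcd(e\nu_j,e)=1,
\]
and that $v(d_j)\leq(p^j-1)/e$ if $r\geq2$. This is clear for $j=0$. Assume it for $j$, with $j+1$ small. Write $F_j(a_j+X)=\sum_lc_lX^l$. Then $c_p\in W^\times$, and $c_l\in pW$ for $l\neq0,p$.

The numbers $l\nu_j$ for $1\leq l\leq p$ are distinct modulo $\Z$, because $e>p$. So the nonzero terms $c_l\varpi_j^l$ in this range have distinct valuations, while the terms with $l>p$ have valuation greater than $p\nu_j$. Thus $F_j(y_j)-c_0$ has valuation
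\[
\min_{1\leq l\leq p}\bigl(v(c_l)+l\nu_j\bigr)\in(\nu_j,\,p\nu_j].
\]
This is less than $r+1$, so by \eqref{recursion} it equals $\nu_{j+1}$ if we take $a_{j+1}=c_0$. Moreover $e\nu_{j+1}\equiv le\nu_j\bmod e$ for some $1\leq l\leq p$, and $l$ is prime to $e$.

In the same way $p^{-1}F_j'(y_j)=\sum_l(lc_l/p)\varpi_j^{l-1}$ has valuation at most $(p-1)\nu_j$. So $p^{-1}F_j'(y_j)d_j$ has valuation at most $(p^{j+1}-1)/e$. For $r\geq2$ this is less than $r-1$, and \eqref{recursion} completes the induction.

\textbf{Part 3: conclusion.} Let $j$ be small. Since $\nu_j$ has exact denominator $e$, the element $y_j$ generates $K$ over $K_0$. If $r\geq2$, then $d_j\neq0$, so the minimal polynomial of $y_j$, evaluated at $q_j(\tilde u)$, generates the maximal ideal of $K_0[u]/E^r$. In all cases $q_j$ is therefore onto after inverting $p$.

As $\nu_j\notin\Z$, we have $\nu_j=\max_{a\in W}v(\theta_j(\tilde u-a))$. The valuation of $K_0$ extends uniquely to the field $\Lambda'[1/p]/\ker\theta_j$, so this number depends only on $\ker\theta_j$. The $\nu_j$ are distinct, hence so are these maximal ideals.
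\end{proof}

\begin{rem}
By Lemma \ref{rings}, the ring $\Lambda$ satisfies the hypotheses of Theorem \ref{lower}, with $\tilde u=\iota(u)$. The minimality of $m$ gives $p^{m-1}<mb$. So for fixed $p$ and $n\leq3r$ we have $m=(1+o(1))\log_p(er)$ as $er\to\infty$. The ratio of the rank $enm+1$ to the lower bound is thus $(1+o(1))\,n/r$.

Some hypothesis on $K$ is needed in Theorem \ref{lower}. For $e=1$, the ring $\huaS/E^r$ with $\varphi(E)=E^p$ satisfies the remaining hypotheses and has rank $r$.
\end{rem}

\end{document}
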